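\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{main}{Theorem}
\theoremstyle{remark}
\newtheorem{claiminner}{Claim}
\newenvironment{claim}[1]{\renewcommand\theclaiminner{#1}\claiminner}{\endclaiminner}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hh}{\widehat{\mathbb{H}}^{p,1}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Conformal deformations, trees, and surfaces]{Conformal deformations, trees, and surfaces via ${\rm SO}(p,2)$-higher Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

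\begin{document}

\begin{abstract}
We use the $\SO(p,2)$-higher Teichm\"uller space of a closed hyperbolic $p$-manifold to extract topology from the deformations of its flat conformal structure. If the deformations of a closed hyperbolic $3$-manifold in $\SO(4,1)$ are unobstructed and have dimension $d$, we show that the manifold contains at least $d$ non-isotopic embedded quasi-Fuchsian surfaces. This proves one direction of a conjecture of Kapovich, in quantitative form, at smooth points of the representation variety and, more generally, at points of odd multiplicity. In every dimension we obtain actions on real trees. The proof rests on a Borsuk--Ulam theorem for the higher Teichm\"uller space, and on a universal comparison between the length spectrum of a quasi-Fuchsian anti-de Sitter manifold and those of two negatively curved metrics.
\end{abstract}

\maketitle

\section{Introduction}

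Let $\M=\mathbb{H}^p/\Gamma$ be a closed orientable hyperbolic manifold of dimension $p\ge3$. Its hyperbolic structure is rigid, but its flat conformal structure need not be: The inclusion $\rho_0:\Gamma\to\SO(p,1)$ can deform inside $\SO(p+1,1)$. Two classical constructions relate deformations to hypersurfaces:
\begin{enumerate}[(a)]
\item \emph{Bending:} A family of $d$ disjoint, two-sided, totally geodesic hypersurfaces gives $d$ independent deformations, see Johnson and Millson \cite{JM}.
\item \emph{Ideal points:} A divergent family of representations into a group of rank one gives an action on a tree and, for $p=3$, an incompressible surface, see Culler and Shalen \cite{CS} and Morgan and Shalen \cite{MS1,MS2}.
\end{enumerate}

In 1994 Kapovich \cite[Conjecture~1]{Ka} conjectured that, for $p=3$, the representation $\rho_0$ fails to be locally rigid in $\SO(4,1)$ if and only if $\M$ contains an incompressible surface that is not a virtual fiber, that is, an embedded quasi-Fuchsian surface. Construction (b) does not produce this surface, because a family of deformations in $\SO(4,1)$ need not diverge. Bending itself is periodic.

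The situation is different in the real form $\SO(p,2)$ of the same complex group. There the deformations of $\rho_0$ fill a \emph{higher Teichm\"uller space} $\T$, by work of Barbot \cite{Ba} extended by Beyrer and Kassel \cite{BK}. Mazzoli and Viaggi \cite{MV} proved that the diameter is a proper function on the corresponding moduli spaces, and observed that bending makes these spaces non-compact. In this paper we start from a local deformation, with no hypersurface given, and we establish three facts:
\begin{enumerate}[(a)]
\item \emph{Deformations reach infinity:} Under a parity condition, a $d$-dimensional family of conformal deformations forces $\T$ to be large at infinity, see Theorem~\ref{thm:borsuk}.
\item \emph{Two metrics control the lengths:} The length spectrum of a point of $\T$ is uniformly comparable to the sum of two negatively curved ones, see Theorem~\ref{thm:lengths}.
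\item \emph{Deformations give topology:} Together, these yield actions on trees and embedded surfaces, see Theorems~\ref{thm:surfaces} and~\ref{thm:trees}.
\end{enumerate}

\subsection*{Deformations and surfaces}
View $\rho_0$ as a point of the reduced complex variety $R:=\Hom(\Gamma,\OO(p+2,\C))$ and set
\[
d(\M):=\dim_{\rho_0}R-\dim\OO(p+2,\C),\qquad \mu(\M):=\text{multiplicity of $R$ at $\rho_0$}.
\]
The infinitesimal deformations of $\rho_0$ form the space $H^1(\Gamma,\R^{p,1})$, so that $d(\M)\le\dim H^1(\Gamma,\R^{p,1})$. We say that the deformations are \emph{unobstructed} if equality holds. In that case $\rho_0$ is a smooth point and $\mu(\M)=1$. If $\rho_0$ is not locally rigid in $\SO(p+1,1)$, then $d(\M)\ge1$.

\begin{main}\label{thm:surfaces}
Let $\M$ be a closed orientable hyperbolic $3$-manifold whose deformations are unobstructed or, more generally, such that $\mu(\M)$ is odd. Then $\M$ contains at least $d(\M)$ pairwise non-isotopic, connected, two-sided, embedded quasi-Fuchsian surfaces.
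\end{main}

Comments:
\begin{itemize}
\item This is the ``only if'' direction of Kapovich's conjecture at points of odd multiplicity. The lower bound on the number of surfaces is a converse to the count of Johnson and Millson. We do not prove the conjecture at singular points of even multiplicity, and we do not address the ``if'' direction.
\item When $\dim H^1(\Gamma,\R^{3,1})=1$ no hypothesis is needed: Either $\rho_0$ is locally rigid in $\SO(4,1)$, or $\M$ contains an embedded quasi-Fuchsian surface.
\item Scannell \cite{Sc} showed that the smallest hyperbolic Fibonacci manifold, which is not Haken, has $H^1(\Gamma,\R^{3,1})\ne0$. So $d(\M)$ cannot be replaced by $\dim H^1(\Gamma,\R^{3,1})$ for arbitrary $\M$. By Theorem~\ref{thm:surfaces}, every non-Haken manifold with $H^1(\Gamma,\R^{3,1})\neq0$ has obstructed deformations.
\item The surfaces need not be disjoint or totally geodesic. For deformations supported on branched totally geodesic complexes, see Monroe \cite{Mo} and the references therein.
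\end{itemize}

\subsection*{Deformations and trees}
Theorem~\ref{thm:surfaces} is deduced from a statement that holds in every dimension. An action on an $\R$-tree is \emph{irreducible} if it preserves no point, no end, and no line. Arcs are always non-degenerate, and a group \emph{fixes} an arc if it fixes it pointwise.

\begin{main}\label{thm:trees}
Let $\M=\mathbb{H}^p/\Gamma$ be a closed orientable hyperbolic manifold with $p\ge3$, $d:=d(\M)\ge1$, and $\mu(\M)$ odd. For any non-cyclic subgroups $\Delta_1,\dots,\Delta_{d-1}$ of $\Gamma$, there is an irreducible action of $\Gamma$ on an $\R$-tree in which no $\Delta_i$ fixes an arc.
\end{main}

\subsection*{The \texorpdfstring{$\SO(p,2)$}{SO(p,2)}-higher Teichm\"uller space}
Let $\R^{p,2}$ be $\R^{p+2}$ with a form $\ip{\bullet}{\bullet}$ of signature $(p,2)$. The quadric
\[
\Hh:=\{x\in\R^{p,2}\mid\ip xx=-1\}
\]
is the double cover of anti-de Sitter space. We fix a time orientation on it. We denote by $G<\OO(p,2)$ the subgroup of index two that preserves this orientation, and note that $-\mathrm{id}\in G$.

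A representation $\rho:\Gamma\to G$ of a torsion-free group is \emph{quasi-Fuchsian} if it is discrete, faithful, and preserves an acausal $(p-1)$-sphere in $\partial\Hh$. Such representations are $\mathbb{H}^{p,1}$-convex cocompact \cite{BM,DGK}. For $\gamma\in\Gamma$, we write $\ell_\rho(\gamma)$ for the logarithm of the spectral radius of $\rho(\gamma)$.

For $\Gamma=\pi_1(\M)$ as above, let $\mathcal{R}\subset\Hom(\Gamma,G)$ be the set of conjugates of the representations in the connected component of $\rho_0$. By \cite{Ba}, all of them are quasi-Fuchsian. We set $\T:=\mathcal{R}/G$. The reflection $\rr$ in the hyperplane $\R^{p,1}\subset\R^{p,2}$ reverses the time orientation and commutes with $\rho_0$, so it acts on $\T$ by conjugation. A map $\Phi$ from $\T$ to a vector space is \emph{odd} if $\Phi\circ\rr=-\Phi$.

\begin{main}\label{thm:borsuk}
Suppose that $d:=d(\M)\ge1$ and that $\mu(\M)$ is odd. Then the zero set of every continuous odd map $\Phi:\T\to\R^{d-1}$ is non-compact. In particular, $\T$ is non-compact.
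\end{main}

Comments:
\begin{itemize}
\item By Mostow rigidity, $\rr$ has exactly one fixed point in $\T$. The model for the proof is the theorem of Conner and Floyd \cite{CF} that an involution of a closed manifold of positive dimension cannot have exactly one fixed point.
\item The idea of passing between real forms at a smooth point was used by Cooper, Long, and Thistlethwaite \cite{CLT} for real projective and complex hyperbolic deformations.
\end{itemize}

\subsection*{Lengths and negative curvature}
The group $\SO(p,2)$ has rank two, so degenerations in $\T$ naturally give actions on two-dimensional buildings. The next result is what allows us to obtain trees.

\begin{main}\label{thm:lengths}
Let $p\ge2$ and let $\rho:\Gamma\to G$ be any quasi-Fuchsian representation. There are two complete, simply connected, $\rho$-invariant spacelike hypersurfaces $S^+,S^-\subset\Hh$, with sectional curvature at most $-1$, whose translation length functions $\ell^+,\ell^-$ satisfy
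\[
\max\{\ell^+(\gamma),\ell^-(\gamma)\}\le\ell_\rho(\gamma)\le1500\,\big(\ell^+(\gamma)+\ell^-(\gamma)\big),\qquad\gamma\in\Gamma .
\]
\end{main}

Comments:
\begin{itemize}
\item The fact that convex spacelike hypersurfaces have curvature at most $-1$ is well known, see \cite{BM,MST}. The point is the second inequality, whose constant is independent of $\rho$, $\Gamma$, and $p$. Bending shows that one convex hypersurface is not enough.
\item Mazzoli and Viaggi \cite{MV} compare $\ell_\rho$ with the lengths on the maximal hypersurface, up to a factor $\sqrt p$. That hypersurface can contain large, almost flat regions, so its rescaled limits need not be trees.
\item The proof also shows which part of a closed geodesic is measured by which hypersurface (Proposition~\ref{pro:progress}). This lets us attach a sign, future or past, to a subgroup that fixes an arc of a limiting tree. The signs provide the odd map to which we apply Theorem~\ref{thm:borsuk}.
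\end{itemize}

\section{Convex hypersurfaces and lengths}\label{sec:lengths}

In this section we prove Theorem~\ref{thm:lengths}.

\subsection{The convex core}
Let $\rho:\Gamma\to G$ be quasi-Fuchsian. We regard its invariant sphere as a cone $\Lambda\subset\R^{p,2}-\{0\}$ of null vectors. Acausality means that $\ip{\theta}{\theta'}<0$ whenever $\theta,\theta'\in\Lambda$ span different rays. Set
\[
C:=\mathrm{conv}(\Lambda)\cap\Hh,\qquad\Omega:=\{x\in\Hh\mid\ip x\theta<0\text{ for all }\theta\in\Lambda\}.
\]
We use the following standard facts, see \cite{BM,Ba,DGK}.
\begin{enumerate}[(F1)]
\item A vector that pairs negatively with all of $\Lambda$ is timelike. We have $C\subset\Omega$, the action of $\Gamma$ on $\Omega$ is free and proper, and $C/\Gamma$ is compact. For $x,y\in\Omega$ we have $\ip x{\rho(\gamma)y}\to-\infty$ as $\gamma\to\infty$, locally uniformly in $x,y$.
\item The set $C$ is the region between two Cauchy hypersurfaces $\partial^\pm C\cong\R^p$ of $\Omega$, its future and past boundary. They may coincide.
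\item For $\gamma\ne1$, the element $\rho(\gamma)$ is proximal. It has attracting and repelling eigenvectors in $\Lambda$, with eigenvalues $e^{\pm\ell_\rho(\gamma)}$. The action on the rays of $\Lambda$ is minimal, and $\Lambda$ depends continuously on $\rho$.
\end{enumerate}
If $x,y\in\Omega$, then $x+y$ is timelike by (F1), and therefore
\begin{equation}\label{eq:lessone}
\ip xy<1 .
\end{equation}

For $z\in C$, we define the \emph{future depth}
\[
\tau^+(z):=\sup\left\{t\in[0,\tfrac\pi2]\;\middle|\;
\begin{array}{c}
\cos t\,z+\sin t\,n\in C\text{ for some}\\
\text{future-directed unit timelike }n\in z^\perp
\end{array}\right\}.
\]
The \emph{past depth} $\tau^-(z)$ is defined in the same way with past-directed vectors.

\begin{lem}\label{lem:depth}
We have $\tau^++\tau^-\le\pi/2$. Moreover, $\tau^\pm(z)$ is lower semicontinuous in the pair $(\rho,z)$.
\end{lem}

\begin{proof}
Let $c_\pm=\cos t_\pm\,z+\sin t_\pm\,n_\pm\in C$, with $n_+$ future-directed and $n_-$ past-directed. Then $\ip{n_+}{n_-}\ge1$, so $0\ge\ip{c_+}{c_-}\ge-\cos(t_++t_-)$. This gives the first statement.

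Now suppose that $(\rho_j,z_j)\to(\rho,z)$ and $t_\pm>0$. By (F3), the point $c_\pm$ is a limit of points of the convex hulls associated with the $\rho_j$. For large $j$, these points are joined to $z_j$ by timelike segments with the same time orientation, whose lengths tend to $t_\pm$.
\end{proof}

\subsection{Smoothing the boundary}

\begin{lem}\label{lem:smoothing}
For every $\epsilon>0$ there is a smooth, invariant, spacelike hypersurface $S\subset\Omega$, equivariantly homeomorphic to $\partial^+C$, with the following properties.
\begin{enumerate}
\item Its past-directed unit normal $\nu$ takes values in $\Omega$.
\item Every unit speed geodesic $x(t)$ of $S$ satisfies $\ddot x=x+\kappa\,\nu$ with $\kappa>0$.
\item If $z\in C$ and $x\in S$ satisfy $z=\cos\alpha\,x+\sin\alpha\,\nu(x)$ with $\alpha\in(0,\pi/2)$, then $\alpha\le\tau^+(z)+\epsilon$.
\end{enumerate}
In particular, $S$ is a Hadamard manifold with sectional curvature at most $-1$.
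\end{lem}

\begin{proof}
Choose an invariant future-directed timelike vector field on $\Omega$. For small $\delta>0$, let $A_\delta$ be the region swept out by flowing $\partial^+C$ for times in $[0,\delta]$, and let $\Sigma$ be its future boundary. Both are compact modulo $\Gamma$.

We first choose $\delta$ so that every future-directed timelike segment of length $\alpha<\pi/2$ from a point $z\in C$ to $A_\delta$ has $\alpha\le\tau^+(z)+\epsilon$. If this were impossible, there would be $\delta_j\to0$ and segments from $z_j\in C$ to $x_j\in A_{\delta_j}$ of length $\alpha_j>\tau^+(z_j)+\epsilon$. By (F1) we can assume that $z_j\to z\in C$, $x_j\to x\in\partial^+C$, and $\alpha_j\to\alpha$. Then $\tau^+(z)\ge\alpha$. But Lemma~\ref{lem:depth} gives $\tau^+(z)\le\alpha-\epsilon$, a contradiction.

Every $y\in\Sigma$ lies outside the convex cone generated by $\Lambda$, so there is $N\in\Omega$ with $\ip yN>0$. By compactness, a union $\mathcal N\subset\Omega$ of finitely many orbits provides such an $N$ for all $y\in\Sigma$. Let $\chi:\R\to\R$ be smooth and convex, with $\chi=0$ on $(-\infty,0]$ and $\chi'>0$ on $(0,\infty)$. Define
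\[
\Psi(y):=\sum_{N\in\mathcal N}\chi(\ip yN),\qquad y\in\Omega .
\]
By (F1) the sum is locally finite. The function $\Psi$ is invariant, vanishes on $C$, and is positive on $\Sigma$. Fix $0<c<\min_\Sigma\Psi$ and set $S:=A_\delta\cap\{\Psi=c\}$.

On $\Hh$, the function $\ip\bullet N$ has gradient $N+\ip yN\,y$, and its Hessian is $\ip yN$ times the metric. The gradient is timelike where $|\ip yN|<1$. Along a flow line in $A_\delta$, the function starts out negative, stays below $1$ by \eqref{eq:lessone}, and has no critical point with value in $(-1,1)$. Hence it is increasing wherever it is positive.

It follows that, on $A_\delta\cap\{\Psi>0\}$, the gradient of $\Psi$ is timelike, past-directed, and a positive combination of points of $\Omega$. Thus $S$ is smooth and spacelike, it meets each flow line once, and (1) holds. The Hessian of $\Psi$ is positive on non-zero vectors tangent to $S$. Along a geodesic of $S$ we have
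\[
0=\mathrm{Hess}\,\Psi(\dot x,\dot x)+\kappa\,\ip{\mathrm{grad}\,\Psi}{\nu},\qquad\ip{\mathrm{grad}\,\Psi}{\nu}<0,
\]
which gives (2). Property (3) holds by the choice of $\delta$. The normal is timelike and the second fundamental form is definite, so the Gauss equation gives the curvature bound.
\end{proof}

From now on, $S^+$ denotes a hypersurface given by Lemma~\ref{lem:smoothing} with $\epsilon=0.02$. We denote by $S^-$ one obtained by exchanging future and past.

\subsection{Progress along a closed geodesic}
Let $\gamma\ne1$, and let $\theta,\theta'\in\Lambda$ be attracting and repelling eigenvectors of $\rho(\gamma)$ with $\ip\theta{\theta'}=-2$. The \emph{axis} of $\gamma$ is the geodesic
\[
z_s:=\tfrac12(e^s\theta+e^{-s}\theta')\in C,\qquad\rho(\gamma)z_s=z_{s+\ell_\rho(\gamma)} .
\]
The next proposition says that $S^\pm$ detects the part of the axis that is not too deep below it. The threshold is chosen so that
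\[
\pi/4<0.82,\qquad\cos(0.82+0.02)>2/3 .
\]

\begin{pro}\label{pro:progress}
For every $\gamma\ne1$, the set $\{s\in[0,\ell_\rho(\gamma)]\mid\tau^\pm(z_s)\le0.82\}$ has Lebesgue measure at most $1500\,\ell^\pm(\gamma)$.
\end{pro}

\begin{proof}
We treat $S=S^+$ and write $\ell=\ell_\rho(\gamma)$. For $v\in\mathrm{conv}(\Lambda)$, consider the positive function $\lambda_v:=-\ip\bullet v$ on $S$. By parts (1) and (2) of Lemma~\ref{lem:smoothing}, it satisfies $\lambda_v''\ge\lambda_v$ along unit speed geodesics. Hence, if $y$ lies at distance $b$ from $x$ in the unit direction $u\in T_xS$, then
\begin{equation}\label{eq:convex}
\lambda_v(y)\ge\lambda_v(x)\cosh b-\ip uv\sinh b .
\end{equation}

The function $\lambda_{z_s}$ is proper by (F1), and its Hessian is positive definite. It therefore has a unique minimum point $x_s$, which depends smoothly on $s$ and satisfies $x_{s+\ell}=\rho(\gamma)x_s$. Let $m(s)$ be the minimum value. Since $z_s$ is orthogonal to $T_{x_s}S$, we have
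\[
z_s=m\,x_s+n\,\nu(x_s),\qquad m,n>0,\quad m^2+n^2=1 .
\]
By part (3) of Lemma~\ref{lem:smoothing}, $\tau^+(z_s)\le0.82$ implies $m(s)\ge2/3$.

Let $w_s:=\dot z_s$, so that $z_s+w_s=e^s\theta$ and $z_s-w_s=e^{-s}\theta'$. As $x_s$ is a critical point of $\lambda_{z_s}$, we have $m'(s)=-\ip{x_s}{w_s}$. So we can write
\[
w_s=w^T+m'\,x_s+k\,\nu(x_s),\qquad w^T\in T_{x_s}S .
\]
Pairing $z_s\pm w_s\in\Lambda$ with $x_s,\nu(x_s)\in\Omega$ gives $|m'|<m$ and $|k|<n$. From $\ip{z_s}{w_s}=0$ we get $mm'+nk=0$, and hence $k^2\le|nk|\le|m'|$. Therefore
\begin{equation}\label{eq:tangent}
1\le\|w^T\|=\sqrt{1+m'^2+k^2}\le1+|m'| .
\end{equation}
We call a parameter $s$ \emph{good} if $m(s)\ge2/3$ and $|m'(s)|\le1/200$.

\begin{claim}{A}
If $s_0<s_1<s_2$ are good and consecutive ones differ by at least $7$, then
\[
\cosh d_S(x_{s_0},x_{s_2})\ge1.11\,\cosh d_S(x_{s_0},x_{s_1}) .
\]
\end{claim}

\begin{proof}[Proof of Claim A]
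We work at the point $x_{s_1}$ and set $e_1:=w^T/\|w^T\|$. For $i=0,2$, let $b_i$ be the distance to $x_{s_i}$ and let $u_i$ be the unit direction pointing to it.

Take $v=z_{s_1}+w_{s_1}$. Then $\lambda_v(x_{s_1})\ge2/3-1/200$. Since $v=e^{s_1-s_2}(z_{s_2}+w_{s_2})$, we also have $\lambda_v(x_{s_2})\le2e^{-7}$. In particular $b_2>0$. By \eqref{eq:convex} and \eqref{eq:tangent},
\[
\ip{u_2}{e_1}\tanh b_2\ge\frac{2/3-1/200-2e^{-7}}{1+1/200}\ge0.65 .
\]
The same argument with $v=z_{s_1}-w_{s_1}$ gives $\ip{u_0}{-e_1}\ge0.65$.

Thus the angle between $u_0$ and $u_2$ is at least $\pi-2\arccos(0.65)$, so its cosine is at most $1-2(0.65)^2=0.155$. Moreover, $\tanh b_2\ge0.65$ gives $\cosh b_2\ge1.315$. The law of cosines in curvature at most $-1$ now yields
\[
\cosh d_S(x_{s_0},x_{s_2})\ge(1-0.155)\cosh b_0\cosh b_2\ge1.11\cosh b_0 .\qedhere
\]
\end{proof}

\begin{claim}{B}
If $m(s)\ge2/3$, there is a good parameter within distance $67$ of $s$.
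\end{claim}

\begin{proof}[Proof of Claim B]
Let $s'$ maximize $t\mapsto m(t)-|t-s|/200$. Then $m(s')\ge2/3$ and $|m'(s')|\le1/200$. Since $m\le1$, we have $|s'-s|\le200/3$.
\end{proof}

Let $L$ be the measure of $\{m\ge2/3\}\cap[0,\ell]$, and assume that $L>0$. For $j\in\mathbb{N}$, the closed set $\{m\ge2/3\}\cap[0,j\ell]$ has measure $jL$. So it contains at least $jL/150$ points at mutual distances at least $150$. By Claim B there are as many good parameters in $[-67,j\ell+67]$, at mutual distances at least $7$.

Let $s$ and $s'$ be the first and the last of these. Applying Claim A repeatedly and using $\log1.11>1/10$, we get
\[
d_S(x_s,x_{s'})\ge\tfrac1{10}\big(jL/150-2\big).
\]
On the other hand, the path $s\mapsto x_s$ is $\gamma$-equivariant, so $d_S(x_s,x_{s'})\le j\,\ell^+(\gamma)+O(1)$ as $j\to\infty$. We conclude that $L\le1500\,\ell^+(\gamma)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lengths}}
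By Lemma~\ref{lem:depth}, at every point of the axis one of $\tau^+,\tau^-$ is at most $\pi/4<0.82$. Hence Proposition~\ref{pro:progress} gives the upper bound on $\ell_\rho$.

On a complete spacelike hypersurface $S$ we have $\cosh d_S(x,y)\le-\ip xy$, see \cite[Lemma~2.1]{MV}. Taking $y=\rho(\gamma)^jx$ and letting $j\to\infty$ gives $\ell^\pm(\gamma)\le\ell_\rho(\gamma)$.\qed

\section{Degenerations}

From now on $\Gamma$ is the fundamental group of a closed orientable hyperbolic $p$-manifold with $p\ge3$. The goal of this section is to associate an irreducible action on a tree with every divergent sequence in $\T$, and to describe the effect of fixing an arc.

\subsection{Bounded lengths}
We use the following facts about a finitely generated group $\Delta$, see Richardson and Slodowy \cite{RS} and \cite[\S1]{JM}.
\begin{enumerate}[(R1)]
\item A sequence in $\Hom(\Delta,G)$ with pointwise bounded traces has a subsequence which, after conjugation, converges to a semisimple representation. Any two semisimple limits of conjugates of one sequence are conjugate.
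\item The representations whose image lies in no proper parabolic subgroup form an open set, on which $G$ acts properly.
\end{enumerate}

In $\Gamma$, every non-trivial element lies in a unique maximal cyclic subgroup, which is malnormal. Every non-cyclic subgroup contains a free group of rank two. We will use two consequences.
\begin{enumerate}[(D1)]
\item A pointwise limit of discrete faithful representations of a non-cyclic subgroup $\Delta<\Gamma$ into $G$ is discrete and faithful.
\item If a homomorphism from $\Gamma$ to a Lie group is discrete and faithful on a non-trivial normal subgroup $\Delta$, then it is discrete and faithful.
\end{enumerate}
To see these, fix non-commuting $a,b\in\Delta$, and let $\delta$ be an element whose image is close to the identity. In (D1), the Zassenhaus lemma shows that $\delta$, $a\delta a^{-1}$, $b\delta b^{-1}$ generate a nilpotent, hence cyclic, group. In (D2), discreteness on $\Delta$ gives $[\delta,a]=[\delta,b]=1$. In both cases $\delta=1$.

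\begin{lem}\label{lem:margulis}
For every non-cyclic subgroup $\Delta<\Gamma$, there are a finite set $W\subset\Delta-\{1\}$ and $\eta>0$ such that $\sum_{\gamma\in W}\ell_\rho(\gamma)\ge\eta$ for all $\rho\in\mathcal R$.
\end{lem}

\begin{proof}
We can assume that $\Delta$ is finitely generated. If the statement fails, there are $\rho_n\in\mathcal R$ with $\ell_{\rho_n}\to0$ pointwise on $\Delta$. By (R1) we obtain a semisimple limit on $\Delta$ in which all eigenvalues have modulus one. Its traces are bounded, and the trace form is non-degenerate on the algebra that it spans, so its image is bounded. This contradicts (D1).
\end{proof}

\begin{lem}\label{lem:normal}
Let $N$ be a non-trivial normal subgroup of $\Gamma$ and let $\rho_n\in\mathcal R$. If $\ell_{\rho_n}(\gamma)$ is bounded for each $\gamma\in N$, then $[\rho_n]$ has a convergent subsequence in $\T$.
\end{lem}

\begin{proof}
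Exhaust $N$ by finitely generated subgroups $N_1<N_2<\cdots$. By (R1) we can pass to a subsequence so that, for every $j$, suitable conjugates of $\rho_n|_{N_j}$ converge to a semisimple representation $\sigma_j$. The semisimplification of $\sigma_{j+1}|_{N_j}$ is conjugate to $\sigma_j$, so
\[
\dim\mathrm{span}\,\sigma_j(N_j)\le\dim\mathrm{span}\,\sigma_{j+1}(N_j)\le\dim\mathrm{span}\,\sigma_{j+1}(N_{j+1}).
\]
For large $j$ these are equalities. Then $\sigma_{j+1}|_{N_j}$ is semisimple, and after conjugation we can assume that it equals $\sigma_j$. A diagonal argument now allows us to conjugate the $\rho_n$ so that $\rho_n|_N$ converges pointwise to a semisimple representation $\sigma$. By (D1), $\sigma$ is discrete and faithful.

We claim that $\sigma(N)$ lies in no proper parabolic subgroup. Let $H$ be its Zariski closure, which is reductive, and let $X$ be the symmetric space of the semisimple group $[H^0,H^0]$. For $\gamma\in\Gamma$, the semisimple representations $\sigma$ and $\sigma(\gamma\bullet\gamma^{-1})$ have the same character, so they are linearly conjugate. Thus the action of $\Gamma$ on $N$ by conjugation extends to an action on $H$ by automorphisms. This gives an isometric action of $\Gamma$ on $X$.

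The commutator subgroup of $\sigma^{-1}(H^0)$ is a non-trivial normal subgroup of $\Gamma$ that acts properly and freely on $X$. By (D2), $\Gamma$ acts properly on $X$. Since $\Gamma$ has cohomological dimension $p$, we get $\dim X\ge p$. If $H$ were contained in a proper parabolic subgroup, it would be conjugate into $\mathrm{GL}_1(\R)\times\OO(p-1,1)$ or $\mathrm{GL}_2(\R)\times\OO(p-2)$. This would give $\dim X\le\max\{p-1,2\}<p$, so the claim follows.

Fix $\gamma\in\Gamma$. For large $j$, both $\sigma(N_j)$ and $\sigma(\gamma N_j\gamma^{-1})$ span the same algebra as $\sigma(N)$, so neither lies in a proper parabolic subgroup. The element $\rho_n(\gamma)$ conjugates $\rho_n|_{N_j}$ to $\rho_n(\gamma\bullet\gamma^{-1})|_{N_j}$, and both sequences converge. By (R2), $\rho_n(\gamma)$ is bounded. As $\mathcal R$ is closed, this proves the lemma.
\end{proof}

\subsection{Limiting trees}
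Let $\rho_n\in\mathcal R$, with hypersurfaces $S_n^\pm$ and length functions $\ell_n^\pm$. Fix a finite generating set $F$ of $\Gamma$ and a sign $\varepsilon\in\{+,-\}$, and set
\[
D_n^\varepsilon:=\inf_{x\in S_n^\varepsilon}\max_{\gamma\in F}d_{S^\varepsilon_n}(x,\rho_n(\gamma)x).
\]
Suppose that $D_n^\varepsilon\to\infty$. Rescale $S_n^\varepsilon$ by $1/D_n^\varepsilon$, choose basepoints that almost realize the infimum, and take the limit along a non-principal ultrafilter $\omega$. The curvature bound ensures that the limit is an $\R$-tree $T^\varepsilon$ on which $\Gamma$ acts without a global fixed point. This is the construction of Bestvina \cite{Be} and Paulin \cite{Pa}. There is no lower curvature bound here, so arc stabilizers can be large.

\begin{lem}\label{lem:thin}
If $\Delta<\Gamma$ fixes an arc of $T^\varepsilon$, then $\lim_\omega\ell_n^\varepsilon(\gamma)=0$ for every $\gamma\in[\Delta,\Delta]$.
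\end{lem}

Note that the lengths in this statement are not rescaled.

\begin{proof}
All limits are along $\omega$. The arc is a limit of unit speed geodesics $c_n:[-L_n,L_n]\to S_n^\varepsilon$, with $L_n$ comparable to $D_n^\varepsilon$. Each $\delta\in\Delta$ moves the endpoints of $c_n$ by $o(L_n)$. Geodesics converge exponentially in curvature at most $-1$, so there are numbers $t_n(\delta)=o(L_n)$ such that
\[
\sup_{|s|\le L_n/2}d_{S_n^\varepsilon}\big(\rho_n(\delta)c_n(s),\,c_n(s+t_n(\delta))\big)\to0 .
\]
It follows that $t_n(\delta\delta')-t_n(\delta)-t_n(\delta')\to0$. Hence, for $\gamma\in[\Delta,\Delta]$, we have $t_n(\gamma)\to0$, and the displacement of $c_n(0)$ under $\gamma$ tends to zero.
\end{proof}

Let $\Gamma_2$ be the intersection of the subgroups of $\Gamma$ of index at most two, and set $K:=[\Gamma_2,\Gamma_2]$. We recall two facts about an action of $\Gamma$ on an $\R$-tree with no global fixed point, see Culler and Morgan \cite{CM}.
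\begin{itemize}
\item If the action is irreducible, there are two hyperbolic elements with disjoint axes. The commutator of their squares is a hyperbolic element of $K$.
\item If the action is not irreducible, then $\Gamma_2$ fixes an end. Every finitely generated subgroup of $K$ then fixes a ray to that end.
\end{itemize}

\begin{pro}\label{pro:tree}
Suppose that $[\rho_n]$ leaves every compact subset of $\T$. After passing to a subsequence, there is a sign $\varepsilon$ such that $D_n^\varepsilon\to\infty$ and the action on $T^\varepsilon$ is irreducible.
\end{pro}

\begin{proof}
We can assume that each of the sequences $D_n^\pm$ is bounded or tends to infinity. Suppose that neither sign has the required properties, and let $\gamma\in[K,K]$. If $D_n^\varepsilon$ is bounded, then so is $\ell_n^\varepsilon(\gamma)$. If $D_n^\varepsilon\to\infty$, then $T^\varepsilon$ is not irreducible. In this case $\gamma$ lies in the commutator subgroup of a group that fixes a ray, so $\lim_\omega\ell_n^\varepsilon(\gamma)=0$ by Lemma~\ref{lem:thin}.

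By Theorem~\ref{thm:lengths}, $\lim_\omega\ell_{\rho_n}(\gamma)$ is finite for all $\gamma\in[K,K]$. Hence $\ell_{\rho_n}$ is pointwise bounded on the non-trivial normal subgroup $[K,K]$ along a subsequence. This contradicts Lemma~\ref{lem:normal}.
\end{proof}

\subsection{The sign of a subgroup}

\begin{pro}\label{pro:sign}
For every non-cyclic subgroup $\Delta<\Gamma$, there is a continuous odd function $\phi_\Delta:\T\to\R$ with the following property. If $\rho_n\in\mathcal R$ is a sequence with $D_n^\varepsilon\to\infty$, and $\Delta$ fixes an arc of $T^\varepsilon$, then $\phi_\Delta([\rho_n])\neq0$ for $\omega$-almost every $n$.
\end{pro}

\begin{proof}
Let $W$ and $\eta$ be given by Lemma~\ref{lem:margulis} for the non-cyclic group $[\Delta,\Delta]$. Denote by $z_s^\gamma$ the axis of $\rho(\gamma)$, and consider the mean depths
\[
I^\pm(\rho):=\Big(\sum_{\gamma\in W}\ell_\rho(\gamma)\Big)^{-1}\sum_{\gamma\in W}\int_0^{\ell_\rho(\gamma)}\tau^\pm(z_s^\gamma)\,ds .
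\]
They do not change if we conjugate $\rho$ in $G$ or replace $\Lambda$ by $-\Lambda$. So they are functions on $\T$, and $\rr$ exchanges them. By Lemma~\ref{lem:depth} and Fatou's lemma, they are lower semicontinuous and satisfy $I^++I^-\le\pi/2$. Therefore the sets
\[
U^\pm:=\{I^\pm>\pi/4\}
\]
are open, disjoint, and exchanged by $\rr$. Choose an $\rr$-invariant distance on $\T$ and define
\[
\phi_\Delta:=\mathrm{dist}(\bullet,\T-U^+)-\mathrm{dist}(\bullet,\T-U^-).
\]
This function is continuous, odd, and non-zero on $U^+\cup U^-$.

Suppose that $\Delta$ fixes an arc of $T^\varepsilon$. By Proposition~\ref{pro:progress},
\[
I^\varepsilon(\rho_n)\ge0.82\,\Big(1-\frac{1500}{\eta}\sum_{\gamma\in W}\ell_n^\varepsilon(\gamma)\Big).
\]
By Lemma~\ref{lem:thin}, the right hand side tends to $0.82>\pi/4$ along $\omega$. So $[\rho_n]\in U^\varepsilon$ for $\omega$-almost every $n$.
\end{proof}

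\section{Time reversal}

In this section we prove Theorem~\ref{thm:borsuk}. Homology and cohomology have coefficients in $\Z/2$.

\subsection{The fixed point}

\begin{lem}\label{lem:fixed}
The group $G/\{\pm\mathrm{id}\}$ acts freely and properly on $\mathcal R$. The only fixed point of $\rr$ in $\T$ is $o:=[\rho_0]$.
\end{lem}

\begin{proof}
Let $\rho\in\mathcal R$. The rays of $\Lambda$ are spanned by the vectors $(u,f(u))\in\R^p\times\R^2$, for a map $f:\mathbb S^{p-1}\to\mathbb S^1$. Suppose that a non-zero vector $(a,b)$ with $|a|\ge|b|$ is orthogonal to $\Lambda$. Taking $u=\pm a/|a|$, we find that $\Lambda$ contains two opposite vectors, which is impossible. So $\Lambda^\perp$ is negative definite. It has dimension at most one, because the span of $\Lambda$ contains timelike vectors.

By (F3), an invariant subspace either contains $\Lambda$ or is orthogonal to it. Hence $\rho$ preserves no non-zero isotropic subspace, and properness follows from (R2).

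An isometry that commutes with $\rho$ preserves every attracting line. Two distinct such lines pair non-trivially, so the isometry acts as $\pm\mathrm{id}$ on the span of $\Lambda$. If it is not $\pm\mathrm{id}$ on $\R^{p,2}$, then $\Lambda^\perp$ is a timelike line and, up to sign, the isometry is the reflection in the span of $\Lambda$. This reflection reverses time, so the action of $G/\{\pm\mathrm{id}\}$ is free.

If $\rr$ fixes $[\rho]$, then $\rho$ commutes with an isometry that reverses time. By the above, $\rho$ preserves a totally geodesic copy of $\mathbb H^p$ and fixes its normal vector. By Mostow rigidity, $\rho$ is conjugate to $\rho_0$ in $\OO(p,2)=G\cup G\rr$. Since $\rr$ commutes with $\rho_0$, we get $[\rho]=o$.
\end{proof}

Let $R'$ be the union of the irreducible components of $R$ through $\rho_0$ that have maximal dimension. It is invariant under $\rr$, under conjugation by $\OO(p+2,\C)$, and under the complex conjugation that defines $\OO(p,2)$. Its multiplicity at $\rho_0$ is $\mu(\M)$. Set
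\[
Z:=(R'\cap\mathcal R)/G\subset\T .
\]
The set $\mathcal R$ is open and closed in the real points of $R$. By Lemma~\ref{lem:fixed}, $Z$ is therefore a closed $\rr$-invariant subset of $\T$, and it is locally a real analytic set of dimension at most $d=d(\M)$.

\begin{lem}\label{lem:local}
Suppose that $d\ge1$ and that $\mu(\M)$ is odd. There are an $\rr$-invariant open neighborhood $U$ of $o$ in $Z$, a ball $B\subset\R^d$ centered at $0$, and a proper odd map $\pi:U\to B$ such that:
\begin{enumerate}
\item $\pi^{-1}(0)=\{o\}$.
\item A generic point of $B$ has an odd number of preimages, and $\pi$ is a local homeomorphism at each of them.
\end{enumerate}
\end{lem}

\begin{proof}
Embed $\mathcal R$ in $G^F$ by means of the generating set $F$. Choose an $\rr$-invariant real analytic slice to the orbit of $\rho_0$, with coordinates in which $\rr$ is linear. Let $V$ be the intersection of $R'$ with the complexified slice. Near $\rho_0$, the variety $R'$ is the product of $V$ and a manifold. So $V$ has pure dimension $d$ and multiplicity $\mu(\M)$, and its real points form a neighborhood of $o$ in $Z$.

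The Zariski tangent space of $V$ embeds in the complexification of
\[
H^1(\Gamma,\mathfrak{so}(p,2))=H^1(\Gamma,\mathfrak{so}(p,1))\oplus H^1(\Gamma,\R^{p,1}).
\]
The first summand vanishes by Calabi--Weil rigidity, and $\rr$ acts on the second as $-\mathrm{id}$. Hence the projection to the $(-1)$-eigenspace of $\rr$ embeds the germ $V$ in some $\C^k$. The image is invariant under complex conjugation, and $\rr$ acts on it as $-\mathrm{id}$.

Choose a real linear map $\pi:\C^k\to\C^d$ whose kernel meets the tangent cone of $V$ only at $0$. This is possible because the condition is Zariski open and non-empty. On a suitable invariant neighborhood of $0$ in $V$, the map $\pi$ is a proper branched covering of a ball, with $\pi^{-1}(0)=\{0\}$. The number of sheets is the multiplicity $\mu(\M)$, see \cite[\S11]{Ch}. Complex conjugation permutes the $\mu(\M)$ preimages of a real point outside the branch locus, so an odd number of them are real. Restricting $\pi$ to the real points proves the lemma.
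\end{proof}

\subsection{Proof of Theorem~\ref{thm:borsuk}}
By Lemma~\ref{lem:fixed}, $\rr$ acts freely on $Z-\{o\}$. Let $Q$ be the quotient, and let $w\in H^1(Q)$ be the class of the double cover. The space $Q$ is locally a real analytic set of dimension at most $d$. By Borel and Haefliger \cite{BH}, it has a fundamental class $[Q]$ in Borel--Moore homology of degree $d$, which restricts to the generator at every $d$-dimensional regular point.

Let $\pi:U\to B$ be as in Lemma~\ref{lem:local}. Choose a proper, continuous, $\rr$-invariant function $h:Z\to[0,\infty)$ that vanishes only at $o$ and equals $|\pi|$ near $o$. It induces a proper map $Q\to(0,\infty)$. Let $\beta\in H^1_c(Q)$ be the pull-back of the generator of $H^1_c((0,\infty))$, and consider the number
\[
\iota:=\langle w^{d-1}\cup\beta,[Q]\rangle\in\Z/2 .
\]
The generator can be supported in any interval $(a,b)\subset(0,\infty)$. So $\iota$ can be computed in the open set $\{a<h<b\}\subset Q$, for any $a<b$.

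First take $b$ small. By Lemma~\ref{lem:local}, $\pi$ induces a proper map of degree one
\[
\{a<h<b\}\longrightarrow\mathbb{RP}^{d-1}\times(a,b).
\]
Since $\pi$ is odd, $w^{d-1}\cup\beta$ is the pull-back of the generator of the top compactly supported cohomology of the target. Hence $\iota=1$.

Now suppose that $\Phi:\T\to\R^{d-1}$ is continuous and odd, with compact zero set. For large $a$, it does not vanish on $\{h>a\}$. If $d=1$, this set is empty. If $d\ge2$, then $\Phi/|\Phi|$ induces a map from it to $\mathbb{RP}^{d-2}$ that classifies the double cover, so $w^{d-1}$ vanishes there. In both cases $\iota=0$, a contradiction.\qed

\section{Trees and surfaces}

\subsection{Proof of Theorem~\ref{thm:trees}}
Using Proposition~\ref{pro:sign}, consider the continuous odd map
\[
\Phi:=(\phi_{\Delta_1},\dots,\phi_{\Delta_{d-1}}):\T\to\R^{d-1}.
\]
By Theorem~\ref{thm:borsuk}, there is a sequence $[\rho_n]$ that leaves every compact subset of $\T$ and satisfies $\Phi([\rho_n])=0$. By Proposition~\ref{pro:tree}, a subsequence gives an irreducible action on a tree $T^\varepsilon$. By Proposition~\ref{pro:sign}, no $\Delta_i$ fixes an arc of $T^\varepsilon$.\qed

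\subsection{Proof of Theorem~\ref{thm:surfaces}}
Now $p=3$. All surfaces are closed, embedded, two-sided, and incompressible. For a possibly disconnected surface $\Sigma\subset\M$ and $\gamma\in\Gamma$, let $i(\gamma,\Sigma)$ be the translation length of $\gamma$ on the simplicial tree dual to $\Sigma$. It is the sum of the corresponding numbers for the components of $\Sigma$.

Morgan and Shalen \cite{MS2} showed that an action of $\Gamma$ on an $\R$-tree receives an equivariant morphism from the tree dual to an incompressible measured lamination of $\M$. The length function of such a lamination is a limit of length functions of weighted incompressible surfaces, see \cite{MS2} and Oertel \cite{Oe}. We use these results in the following form.

\begin{thm}[Morgan--Shalen, Oertel]\label{thm:ms}
Suppose that $\Gamma=\pi_1(\M)$ acts on an $\R$-tree, and let $E\subset\Gamma$ be a finite set of hyperbolic elements. Then there is a surface $\Sigma\subset\M$ with $i(\gamma,\Sigma)>0$ for every $\gamma\in E$.
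\end{thm}

We can assume that $d=d(\M)\ge1$. Suppose that, up to isotopy, $\M$ contains only $k\le d-1$ connected quasi-Fuchsian surfaces $\Sigma_1,\dots,\Sigma_k$. By Theorem~\ref{thm:trees}, there is an irreducible action of $\Gamma$ on an $\R$-tree $T$ in which no $\pi_1(\Sigma_j)$ fixes an arc. Call a non-empty set $J\subset\{1,\dots,k\}$ \emph{admissible} if the surfaces $\Sigma_j$, $j\in J$, can be isotoped to be disjoint.

\begin{claim}{A}
For every admissible $J$, there is an element $\gamma_J$ that is hyperbolic on $T$ and satisfies $i(\gamma_J,\Sigma_j)=0$ for all $j\in J$.
\end{claim}

\begin{proof}[Proof of Claim A]
Let $T_J$ be the tree dual to a disjoint union of the $\Sigma_j$, $j\in J$. Its vertex stabilizers are finitely generated. If the claim fails, they consist of elliptic isometries of $T$, so by Serre's lemma each of them fixes a point of $T$. This gives an equivariant map from the vertices of $T_J$ to $T$. The map is not constant, because $\Gamma$ fixes no point of $T$. So two adjacent vertices have different images. The stabilizer of the edge between them is conjugate to some $\pi_1(\Sigma_j)$, and it fixes the arc between the two images. This contradicts the choice of $T$.
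\end{proof}

Since $T$ is irreducible, there is also a hyperbolic element $\gamma_0\in K=[\Gamma_2,\Gamma_2]$. We apply Theorem~\ref{thm:ms} to the finite set formed by $\gamma_0$ and the elements $\gamma_J$, and obtain a surface $\Sigma$. There are two cases.

Suppose that all components of $\Sigma$ are quasi-Fuchsian. Then their isotopy classes form an admissible set $J$, and $i(\gamma_J,\Sigma)=0$. This contradicts the choice of $\Sigma$.

Otherwise, by the work of Thurston and Bonahon \cite{Bo}, some component of $\Sigma$ is a fiber of a fibration over the circle, or splits $\M$ into two twisted $I$-bundles. All the other components are then parallel to it, so the tree dual to $\Sigma$ is a line. The group $\Gamma_2$ acts on this line by translations, and $K$ acts trivially. Hence $i(\gamma_0,\Sigma)=0$, which is again a contradiction. This proves Theorem~\ref{thm:surfaces}.\qed

\end{document}
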